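\documentclass[a4paper,11pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,tikz-cd,hyperref}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{constr}[thm]{Construction}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathcal C}\newcommand{\X}{\mathcal X}\newcommand{\Y}{\mathcal Y}
\newcommand{\HH}{\mathcal H}\newcommand{\E}{\mathcal E}\newcommand{\W}{\mathcal W}
\newcommand{\Z}{\mathcal Z}\newcommand{\K}{\mathcal K}\newcommand{\Q}{\mathsf Q}
\newcommand{\one}{\mathbf 1}\newcommand{\emp}{\varnothing}
\newcommand{\id}{\mathrm{id}}\newcommand{\op}{\mathrm{op}}
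\newcommand{\coev}{\mathrm{coev}}\newcommand{\ev}{\mathrm{ev}}
\newcommand{\sX}{\mathfrak X}\newcommand{\sY}{\mathfrak Y}
\newcommand{\Catp}{\mathrm{Cat}^{\mathrm p}_\infty}
\newcommand{\LS}{L_{\mathrm{Sp}}}
\DeclareMathOperator{\Cob}{Cob}\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Span}{Span}\DeclareMathOperator{\Cospan}{Cospan}
\DeclareMathOperator{\He}{He}\DeclareMathOperator{\Met}{Met}
\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Fac}{Fac}\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Surg}{Surg}\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\Ar}{Ar}\DeclareMathOperator*{\colim}{colim}

\title{Recognition of algebraic bordism categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We characterize the algebraic bordism categories of hermitian $K$-theory among all rigid symmetric monoidal $\infty$-categories. Call a rigid category \emph{linear} if pullbacks and pushouts agree in its categories of factorizations, and any two null-bordisms are disjoint in their tensor product. We prove that a linear category is the same thing as a Poincar\'e $\infty$-category together with a connective spectrum over its suspended Grothendieck--Witt spectrum.

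Stably, Poincar\'e $\infty$-categories embed fully faithfully into left rigid categorical spectra. In the idempotent complete case, the image consists of the linear categorical spectra with trivial Picard spectrum, and the other linear ones are classified by $L$-theory.

The main tool is a classification of field theories with values in isotropic correspondences, valid for an arbitrary rigid source.
\end{abstract}

\tableofcontents

\section{Introduction}

Ranicki's algebraic theory of surgery \cite{Ran} replaces a closed manifold by a chain complex with a non-degenerate form, and a null-bordism by a Lagrangian. Its modern setting is Lurie's notion of a \emph{Poincar\'e $\infty$-category}: a stable $\infty$-category $\C$ with a reduced $2$-excisive functor $\Q\colon\C^\op\to\mathrm{Sp}$ whose cross-effect is a perfect pairing \cite{CDH1}. To such a pair Calm\`es et al.\ attach a bordism $\infty$-category $\Cob(\C,\Q)$, whose realization is $\Omega^{\infty-1}\GW(\C,\Q)$ \cite{CDH2}.

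Haugseng and Nikolaus have recently shown that left rigid higher categories can be built from chain complexes of rigid $\infty$-categories \cite{HN}. In this way they assemble the bordism categories of all shifts of $\Q$ into a categorical spectrum $\Cob_{-\infty,\infty}(\C,\Q)$, which localizes to the $L$-theory spectrum $\mathrm L(\C,\Q)$. Manifolds and forms thus give rise to objects of the same kind, and one can ask for a passage in the opposite direction:
\begin{quote}
Which bordism categories are algebraic, and how much of the algebra do they remember?
\end{quote}
We show that they remember all of it, and that they are singled out by two elementary conditions. In particular, the quadratic functor and the duality in the definition of a Poincar\'e $\infty$-category need not be postulated. They are forced by the existence of duals in a symmetric monoidal $\infty$-category.

\subsection*{Main results}

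Let $\X$ be a \emph{rigid category}, by which we mean a small symmetric monoidal $\infty$-category in which every object has a dual. We call the objects of $\X_{\one/}$ \emph{null-bordisms} and write $\emp$ for the initial one. For $f\colon x\to y$, let $\Fac(f)=(\X_{x/})_{/f}$ be the $\infty$-category of factorizations of $f$. We say that $\X$ is \emph{linear} if the following hold.
\begin{enumerate}
\item[(L1)] Each $\Fac(f)$ has pullbacks and pushouts, and a square in $\Fac(f)$ is a pullback if and only if it is a pushout.
\item[(L2)] For all null-bordisms $h$ and $k$, the square
\[
\begin{tikzcd}[sep=small]
\emp\ar[r]\ar[d]&k\ar[d]\\ h\ar[r]&h\otimes k
\end{tikzcd}
\]
is a pullback in $\X_{\one/}$.
\end{enumerate}
Geometric bordism categories satisfy (L2) and rigid stable $\infty$-categories satisfy (L1). Our first result describes the categories that satisfy both.

\begin{introthm}\label{thm:A}
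The $\infty$-category of linear rigid categories is equivalent to the $\infty$-category of Poincar\'e $\infty$-categories $(\C,\Q)$ equipped with a map $E\to\Sigma\GW(\C,\Q)$ from a connective spectrum. The equivalence sends such a datum to
\[
\Cob(\C,\Q)\times_{\|\Cob(\C,\Q)\|}\Omega^\infty E .
\]
In particular, $\Cob$ is a fully faithful functor from Poincar\'e $\infty$-categories to symmetric monoidal $\infty$-categories.
\end{introthm}

The inverse is explicit. The stable $\infty$-category is $\C=\Fac(\id_\one)$, a form on $T\in\C$ is a null-bordism $h$ with an equivalence $\emp\times_h\emp\simeq\Omega T$, and $E$ is the realization $\|\X\|$. The substance of the theorem is that these spaces of forms are always the infinite loop spaces of a Poincar\'e structure, and that together with $\|\X\|$ they determine $\X$.

We call a left rigid categorical spectrum \emph{linear} if every term of its unfolding in the sense of \cite{HN} is linear. We call it \emph{idempotent complete} if, in addition, $\Fac(\id_\one)$ is idempotent complete for each of its categories of cycles.

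\begin{introthm}\label{thm:B}
The functor
\[
\bigl(\C,\Q,\ E\to\mathrm L(\C,\Q)\bigr)\longmapsto \Cob_{-\infty,\infty}(\C,\Q)\times_{\mathrm L(\C,\Q)}E
\]
is fully faithful, from Poincar\'e $\infty$-categories equipped with a spectrum over their $L$-theory to left rigid categorical spectra. It restricts to an equivalence between the data with $\C$ idempotent complete and the idempotent complete linear categorical spectra. The Picard spectrum of the right-hand side is the fibre of $E\to\mathrm L(\C,\Q)$.
\end{introthm}

So an idempotent complete Poincar\'e $\infty$-category is precisely an idempotent complete linear categorical spectrum with trivial Picard spectrum. We do not prove a recognition statement for categorical spectra without idempotent completeness.

Both results rest on a description of the functors \emph{into} algebraic bordism categories. Let $\He(\C,\Q)$ be the $\infty$-category of objects with a possibly degenerate form, and let $\Iso(\C,\Q)=\Span(\He(\C,\Q^{[1]}))$. This contains $\Cob(\C,\Q)$ as the subcategory of non-degenerate objects and morphisms. Call a functor $\X_{\one/}\to\C$ \emph{excisive} if it sends $\emp$ to $0$ and satisfies Mayer--Vietoris for two bordisms attached along complementary parts of a boundary (Definition~\ref{def:exc}).

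\begin{introthm}\label{thm:C}
Let $\X$ be any rigid category and $\Q$ any quadratic functor on a stable $\infty$-category $\C$. Symmetric monoidal functors $\X\to\Iso(\C,\Q)$ are equivalent to symmetric monoidal functors $\X_{\one/}\to\He(\C,\Q)$ whose composite to $\C$ is excisive.
\end{introthm}

None of these results uses the cobordism hypothesis.

\subsection*{Outline of the proof}

A functor $\X\to\Span(\C)$ has, for each $U\in\C$, a \emph{category of fields} $\E_U$ with a zero section $z\colon\X\to\E_U$. Forms on the functor are cohomology classes of $\|\E_U\|$, while forms on null-bordisms are cohomology classes of the comma category of $z$ under the unit. To compare them we would like to apply Quillen's Theorem~B to $z$. Rigidity gives its hypothesis only along the zero section. This suffices for Theorem~\ref{thm:C}, because quadratic functors are sheaves for a topology in which every field is locally zero.

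For linear $\X$, condition (L1) makes $\X_{\one/}$ a right fibration over a stable $\infty$-category, classified by a presheaf $A$ of commutative monoids. Transposition provides orthogonal complements, and these show that the Goodwillie approximation $P_2A$ is a Poincar\'e structure. The trace of an identity morphism provides enough hyperbolic forms to show that $A$ takes values in groups. It follows that the hypothesis of Theorem~B of Quillen holds before sheafification, which forces $A\simeq P_2A$. This gives Theorem~\ref{thm:A}. We deduce Theorem~\ref{thm:B} by unfolding.

\subsection*{Related work}

The categories $\Cob(\C,\Q)$, the surgery equivalence and the universal property of the metabolic sequence are due to \cite{CDH2}. Categories of surgery data are studied further by Hebestreit and Steimle \cite{HS}, and we claim no novelty for Proposition~\ref{prop:surg}. The unfolding equivalence was proposed by Lurie and proved in \cite{HN}; see also Heine \cite{Hei}. Functors into span categories are described by twisted arrow categories in \cite{Bar,HHLN}, and G\"odicke, Ho and Stern treat higher spans \cite{GHS}.

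Classical axiomatizations of relations and spans, such as those of Carboni--Walters \cite{CW} and Lack--Walters--Wood \cite{LWW}, use non-invertible $2$-cells and involve no forms. Retracts $\one\to x\to\one$ are used to produce Hopf algebras by Johnson-Freyd and Reutter \cite{JFR}. Our excision condition is modelled on that of Ayala and Francis \cite{AF}, and the use of topoi in Goodwillie calculus follows \cite{ABFJ}. We know of no earlier intrinsic characterization of algebraic bordism categories.

\subsection*{Organization}

Section~\ref{sec:back} collects background, and Section~\ref{sec:fields} proves Theorem~\ref{thm:C}. Theorem~\ref{thm:A} is proved in Section~\ref{sec:lin} and Theorem~\ref{thm:B} in Section~\ref{sec:spectra}. Section~\ref{sec:ex} gives examples and consequences.

\subsection*{Notation}

\begin{itemize}
\item Stable $\infty$-categories are small, and are symmetric monoidal under $\oplus$.
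\item $\|\X\|$ is the realization of $\X$, and $\X^\simeq$ is its core.
\item $\Map^\otimes$ is the space of symmetric monoidal functors.
\item We identify connective spectra with $E_\infty$-groups.
\end{itemize}

\section{Background}\label{sec:back}

In this section we record the facts we need about rigid categories, quadratic functors and algebraic bordisms.

\subsection{Rigid categories}

Let $\X$ be a rigid category and put $\HH=\X_{\one/}$. This is symmetric monoidal, and its unit $\emp$ is initial. For $h\colon\one\to x$ we have $\HH_{h/}\simeq\X_{x/}$. Let $\Tw(\X)\to\X^\op\times\X$ be the left fibration for the mapping spaces, and $j\colon\HH\to\Tw(\X)$ the inclusion.

\begin{defn}
The \emph{gluing square} of $f\colon x\to y$ and $g\colon y\to w$ is the left square below, in $\Tw(\X)$. The \emph{tensor square} of $h\colon\one\to a\otimes b$, $u\colon a\to a'$ and $v\colon b\to b'$ is the right square, in $\HH$.
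\[
\begin{tikzcd}[sep=small]
\id_y\ar[r]\ar[d]&g\ar[d]\\ f\ar[r]&gf
\end{tikzcd}
\qquad\qquad
\begin{tikzcd}[sep=small]
h\ar[r]\ar[d]&(\id\otimes v)h\ar[d]\\ (u\otimes\id)h\ar[r]&(u\otimes v)h
\end{tikzcd}
\]
\end{defn}

\begin{obs}
The equivalence $\X(x,y)\simeq\X(\one,x^\vee\otimes y)$ defines a symmetric monoidal functor $\tau\colon\Tw(\X)\to\HH$, $f\mapsto f^t$. It is natural in $\X$ and satisfies $\tau j\simeq\id$. It carries the gluing square of $(f,g)$ to the tensor square of $(\coev_y,f^\vee,g)$. For fixed $x$, the functor $f\mapsto f^t$ from $\X_{x/}$ to $\HH$ is right adjoint to $x\otimes-$.
\end{obs}

\begin{lemma}\label{lem:comma}
Let $z\colon\X\to\E$ be a symmetric monoidal functor. For $e\in\E$ put $M(e)=\|\E_{e/}\times_\E\X\|$, which is contravariant in $e$.
\begin{enumerate}[(i)]
\item Tensoring with $w\in\X$ gives an equivalence $M(e)\to M(e\otimes zw)$, natural in $e$.
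\item $M\circ z$ inverts every morphism of $\X$.
\end{enumerate}
\end{lemma}
\begin{proof}
The functor $(y,\,e\to zy)\mapsto(y\otimes w,\,e\otimes zw\to z(y\otimes w))$ has a right adjoint, given by transposition. This proves (i). For $f\colon w\to w'$, the natural transformation $\id\otimes f$ gives a homotopy from $M(\one)\to M(zw)$ to the composite $M(\one)\to M(zw')\to M(zw)$. So (ii) follows from (i).
\end{proof}

\begin{obs}\label{obs:cover}
A \emph{covering} is a symmetric monoidal functor $\X\to\Y$ of rigid categories that is a left fibration. By duality it is also a right fibration, so it is classified by a functor that inverts all morphisms. Hence $\X\simeq\Y\times_{\|\Y\|}\|\X\|$, where $\|\X\|$ and $\|\Y\|$ are $E_\infty$-groups. Conversely, for a map of $E_\infty$-groups $E\to\|\Y\|$, the pullback $\Y\times_{\|\Y\|}E$ is a covering with realization $E$. Coverings induce equivalences on undercategories, so a covering of a linear category is linear.
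\end{obs}

\subsection{Quadratic functors}

A functor $\Q\colon\C^\op\to\mathrm{Sp}$ is \emph{quadratic} if it is reduced and $2$-excisive; the pair $(\C,\Q)$ is then called \emph{hermitian}. We have $\Q(T\oplus U)\simeq\Q(T)\oplus\Q(U)\oplus B(T,U)$, with $B$ symmetric and exact in each variable. We use two facts from \cite[\S1.1]{CDH1}.
\begin{enumerate}
\item[(Q1)] The fibre of $\Q(T)\to B(T,T)^{hC_2}$ is exact in $T$.
\item[(Q2)] A cofibre sequence $S\to S''\to S'$ gives a fibre sequence
\[\Q(S')\to\Q(S'')\to\Q(S)\times_{B(S,S)}B(S,S'').\]
\end{enumerate}
The pair is \emph{Poincar\'e} if $B(T,U)\simeq\hom(T,DU)$ for a functor $D$ and the canonical map $T\to DDT$ is always an equivalence.

A quadratic functor with $\Omega^\infty\Q\simeq *$ is zero. Indeed $B$ vanishes by shifting one variable, so $\Q$ is exact, and we can shift again.

\begin{lemma}\label{lem:P2}
The functor $\Omega^\infty$ is fully faithful from quadratic functors to presheaves of commutative monoids on $\C$. If $A$ is such a presheaf and $A(0)\simeq*$, then its $2$-excisive approximation $P_2A$ lies in the image.
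\end{lemma}
\begin{proof}
Recall that $P_2A=\colim_nT_2^nA$. Here $T_2A(U)$ is the limit of $A$ over a punctured $3$-cube whose three minimal vertices are $0$. Every vertex receives a map from one of these, so the limit does not change if we replace $A$ by its unit component $A^\circ$. Thus $P_2A\simeq P_2A^\circ$. Now $A^\circ$ takes values in connective spectra, and $\Omega^\infty$ commutes with finite limits and sequential colimits. So $P_2A\simeq\Omega^\infty\Q$, where $\Q$ is $P_2A^\circ$ formed in spectra.

For any quadratic $\Q$, the map $P_2(\tau_{\ge0}\Q)\to\Q$ is likewise an equivalence on $\Omega^\infty$, and hence an equivalence. So maps $\Q\to\Q'$ of quadratic functors are the same as maps $\tau_{\geq0}\Q\to\Q'$, which gives full faithfulness.
\end{proof}

We give $\C$ the Grothendieck topology in which every non-empty sieve is covering. In particular $0\to U$ is a cover for every $U$.

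\begin{lemma}\label{lem:sheaf}
Quadratic functors are sheaves.
\end{lemma}
\begin{proof}
The topology is generated by single morphisms, so it suffices to check descent for the \v Cech nerve of a morphism. An exact functor $\C^\op\to\mathrm{Sp}$ sends this to a \v Cech conerve, which is a limit diagram in spectra. Descent for $B(T,T)$ follows by treating the two variables separately. It passes to $B(T,T)^{hC_2}$, and then to $\Q$ by (Q1).
\end{proof}

\begin{obs}\label{obs:lifts}
The right fibration $\He(\C,\Q)\to\C$ classified by $\Omega^\infty\Q$ is symmetric monoidal under orthogonal sum. Let $N\colon\K\to\C$ be a symmetric monoidal functor. Then $\colim_{k\in\K}\Map(-,Nk)$ is a presheaf of commutative monoids, and symmetric monoidal lifts of $N$ to $\He(\C,\Q)$ are the same as maps of commutative monoids from this presheaf to $\Omega^\infty\Q$. Indeed, this colimit is left adjoint to unstraightening, and it is symmetric monoidal because products of spaces commute with colimits.
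\end{obs}

\subsection{Algebraic bordisms}

Suppose that $\mathcal A$ has pullbacks. Functors $\X\to\Span(\mathcal A)$ are then equivalent to functors $\Tw(\X)^\op\to\mathcal A$ that send gluing squares to pullbacks \cite[Theorem 2.18]{HHLN}. Since $\Tw$ and $\Span$ preserve products, the same holds for symmetric monoidal functors.

An object of $\Iso(\C,\Q)=\Span(\He(\C,\Q^{[1]}))$ is a pair $(V,q)$ with $q\in\Omega^{\infty-1}\Q(V)$. A morphism $f\colon(V,q)\to(V',q')$ is a span $V\leftarrow L_f\to V'$ with a homotopy $q|_{L_f}\simeq q'|_{L_f}$. Put
\[
T_f=\fib(L_f\to V\oplus V'),\qquad S_f=\fib(L_f\to V').
\]
Combining this homotopy with the null-homotopy of $T_f\to V\oplus V'$ gives a form $q_f\in\Omega^\infty\Q(T_f)$ and a pairing $\nu_f\in\Omega^\infty B(L_f,T_f)$. For Poincar\'e $(\C,\Q)$, the category $\Cob(\C,\Q)$ of \cite[\S2.3]{CDH2} is the subcategory where the forms $q$ and the pairings $\nu_f$ are perfect.

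\begin{obs}\label{obs:pair}
Let $h\colon0\to(V,q)$ and $f\colon(V,q)\to(V',q')$ be morphisms in $\Iso(\C,\Q)$.
\begin{enumerate}[(i)]
\item The pairing between $T_{fh}$ and $T_h$ given by the form $q_{fh}$ is the pullback of $\nu_h$ along $T_{fh}\to L_{fh}\to L_h$. Indeed, the null-homotopy of $q'$ on $L_{fh}=L_h\times_VL_f$ is the concatenation of the homotopies on $L_h$ and on $L_f$. The latter contributes nothing to this pairing, since $T_h\to L_f$ is null.
\item For the coevaluation of $(V,q)$ we have $L\simeq V$ and $T\simeq\Omega V$, and $\nu$ is the polarization of $q$ up to sign.
\end{enumerate}
\end{obs}

\section{Field theories in algebraic bordisms}\label{sec:fields}

Our goal in this section is Theorem~\ref{thm:C}. We first ignore the forms, and then add them by a descent argument. Throughout, $\X$ is an arbitrary rigid category.

\subsection{Categories of fields}

\begin{constr}\label{con:fields}
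Let $F\colon\X\to\Span(\C)$ be symmetric monoidal. Write $V_x=F(x)$, and define $L_f$, $T_f$ and $S_f$ as above. For $U\in\C$, the \emph{category of fields} is the rigid category
\[
\E_U=\X\times_{\Span(\C)}\Span(\C_{U/}),
\]
where $\Span(\C_{U/})$ is symmetric monoidal under products. An object is a pair $(x,v)$ with $v\colon U\to V_x$. A morphism over $f$ is a map $U\to L_f$ compatible with the given maps. This construction is contravariant in $U$, and $\E_0=\X$. So $0\to U\to0$ induces functors
\[
\X\xrightarrow{\ z\ }\E_U\longrightarrow\X .
\]
We write $M_U$ for the functor of Lemma~\ref{lem:comma} associated to $z$.

The morphisms $zx\to zy$ over $f$ form the space $\Map(U,T_f)$. The morphisms $(x,v)\to zy$ over $f$ are the lifts of $v$ to $S_f$. By the Yoneda lemma we obtain functors
\[
T\colon\Tw(\X)\to\C,\qquad S\colon\X_{x/}\to\C_{/V_x},
\]
the first of which is symmetric monoidal. For $f\colon x\to y$ and $g\colon y\to w$, the equivalence $L_{gf}\simeq L_f\times_{V_y}L_g$ gives a cofibre sequence
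\begin{equation}\label{eq:cof}
T_f\longrightarrow T_{gf}\longrightarrow S_g,
\end{equation}
natural in $f$ and $g$, with boundary map $S_g\to V_y\to\Sigma T_f$. In particular, $T$ sends gluing squares to pushouts.
\end{constr}

\begin{defn}\label{def:exc}
A functor $\HH\to\C$ is \emph{excisive} if it sends $\emp$ to $0$ and tensor squares to pushouts.
\end{defn}

The square in (L2) is a tensor square, so an excisive functor sends $\otimes$ to $\oplus$. As the unit of $\HH$ is initial, it is then symmetric monoidal in a unique way \cite[\S2.4.3]{HA}.

\begin{propn}\label{prop:under}
The assignment $F\mapsto Tj$ is an equivalence from $\Map^\otimes(\X,\Span(\C))$ to the space of excisive functors $\HH\to\C$. Moreover, $T\simeq Tj\tau$.
\end{propn}
\begin{proof}
Symmetric monoidal functors $\X\to\Cospan(\C)$ correspond to symmetric monoidal functors $K\colon\Tw(\X)\to\C$ that send gluing squares to pushouts. The map $F\mapsto T$ is natural in $\X$, so by the Yoneda lemma for rigid categories it is induced by a functor $\Span(\C)\to\Cospan(\C)$. This functor sends $V$ to $\Omega V$, and sends $V\leftarrow L\to V'$ to
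\[
\Omega V\to\fib(L\to V\oplus V')\leftarrow\Omega V'.
\]
It is an equivalence, because rotation of fibre sequences is one.

For $K$ as above, gluing gives an equivalence
\[
K((u\otimes v)h)\simeq K(h)\amalg_{K(\id_a)\oplus K(\id_b)}\bigl(K(u)\oplus K(v)\bigr),
\]
natural in $u\in\X_{a/}$ and $v\in\X_{b/}$. Hence $Kj$ is excisive. Conversely, if $N$ is excisive then $N\tau$ sends gluing squares to pushouts. We have $j^*\tau^*\simeq\id$, so it remains to show that $\tau^*j^*$ is an equivalence.

By the Yoneda lemma again, $\tau^*j^*$ is induced by a symmetric monoidal endofunctor $\epsilon$ of $\Cospan(\C)$. The object $\epsilon(b)$ is the apex of the cospan $\coev_b$, and the inclusion of the second tensor factor is an equivalence $b\to\epsilon(b)$. Under this equivalence, $\epsilon$ sends a morphism $0\to m\leftarrow b$ to itself. So $\epsilon$ is essentially surjective, and fully faithful on morphisms out of the unit. By rigidity it is an equivalence.
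\end{proof}

\subsection{Forms}

\begin{constr}\label{con:theta}
Fix $F\colon\X\to\Span(\C)$. The left fibration classified by $f\mapsto\Map(U,L_f)$ is $\Tw(\E_U)^\op\to\Tw(\X)^\op$, so this functor has colimit $\|\E_U\|$. By Observation~\ref{obs:lifts}, a symmetric monoidal lift of $F$ to $\Iso(\C,\Q)$ is therefore a map of presheaves of commutative monoids
\[
q\colon\|\E\|\longrightarrow\Omega^{\infty-1}\Q .
\]
Since $\Q(0)=0$, the composite $qz$ is canonically trivial. So $q$ sends a morphism $\one\to zy$ to a loop, and we get a map of commutative monoids
\[
A\longrightarrow\Omega^\infty\Q,\qquad\text{where}\quad A(U):=M_U(\one)=\colim_{h\in\HH}\Map(U,T_h).
\]
This is a symmetric monoidal lift of $Tj$ to $\He(\C,\Q)$. In the universal case we obtain a symmetric monoidal functor
\[
\theta\colon\Iso(\C,\Q)_{0/}\longrightarrow\He(\C,\Q),\qquad h\mapsto(T_h,q_h),
\]
which is natural in hermitian functors.
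\end{constr}

\begin{thm}\label{thm:fields}
The assignment $F\mapsto\theta\circ F_{\one/}$ is an equivalence from $\Map^\otimes(\X,\Iso(\C,\Q))$ to the space of symmetric monoidal functors $\HH\to\He(\C,\Q)$ whose composite to $\C$ is excisive.
\end{thm}
\begin{proof}
By Proposition~\ref{prop:under} we may fix the underlying functor $\X\to\Span(\C)$. We must then show that the map
\begin{equation}\label{eq:forms}
\Map(\|\E\|,\Omega^{\infty-1}\Q)\longrightarrow\Map(A,\Omega^\infty\Q)
\end{equation}
between spaces of maps of commutative monoids is an equivalence. By Lemma~\ref{lem:sheaf} we may work in the $\infty$-topos of sheaves on $\C$.

We claim that $A\to\|\X\|\to\|\E\|$ is a fibre sequence of sheaves. Let $\mathcal M_U\to\E_U$ be the right fibration classified by $M_U$. Its realization is that of the comma category of triples $(e,y,e\to zy)$. This is $\|\X\|$, since the projection to $\X$ has the right adjoint $y\mapsto(zy,y,\id)$. Taking nerves gives a map of simplicial presheaves $N_\bullet\mathcal M\to N_\bullet\E$ with realization $z\colon\|\X\|\to\|\E\|$.

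For a vertex $i\in[n]$, consider the map
\[
N_n\mathcal M\longrightarrow N_n\E\times_{N_0\E}N_0\mathcal M
\]
over $N_n\E$. On the fibre over $e_0\to\dots\to e_n$ it is $M_U(e_n)\to M_U(e_i)$. By Lemma~\ref{lem:comma}(ii), it becomes an equivalence after pullback along $z\colon N_n\X\to N_n\E$. But this last map is an effective epimorphism of sheaves, since every section over $U$ restricts along the cover $0\to U$ to a point of $N_n\E_0=N_n\X$. So $N_\bullet\mathcal M\to N_\bullet\E$ is a cartesian transformation of simplicial sheaves. Descent \cite[Theorem 6.1.3.9]{HTT} now gives
\[
N_0\mathcal M\simeq N_0\E\times_{\|\E\|}\|\X\|,
\]
and taking the fibre over the unit proves the claim.

Both $\|\X\|$ and $\|\E\|$ are commutative groups, and $z$ has a retraction. So $\|\E\|\simeq\|\X\|\times E'$, and the claim says that $A\simeq\Omega E'$. The sheaf $E'$ is connected, because it is the sheafification of a presheaf that is contractible at $0$. The constant factor $\|\X\|$ contributes nothing to the source of \eqref{eq:forms}, as $\Q(0)=0$. Thus \eqref{eq:forms} is the map given by looping. It is an equivalence because $\Omega$ identifies connected commutative groups in an $\infty$-topos with commutative groups \cite[\S5.2.6]{HA}.
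\end{proof}

\subsection{Surgery}

Let $(\C,\Q)$ be Poincar\'e and let $x=(V,q)$ be an object of $\Cob(\C,\Q)$. Let $\Surg(x)\to\C_{/V}$ be the right fibration whose fibre at $S\to V$ is the space of null-homotopies of $q|_S$. Applying the map $q$ of Construction~\ref{con:theta} to morphisms $(x,v)\to zy$ lifts $f\mapsto S_f$ to a functor $\Cob(\C,\Q)_{x/}\to\Surg(x)$. For $x=0$ this is $\theta$. The \emph{surgery equivalence} of \cite[\S2.4]{CDH2} says that this functor is an equivalence on cores.

\begin{propn}\label{prop:surg}
The functor $\Cob(\C,\Q)_{x/}\to\Surg(x)$ is an equivalence. In particular $\theta$ gives $\Cob(\C,\Q)_{0/}\simeq\He(\C,\Q)$, and $\Cob(\C,\Q)$ is linear.
\end{propn}
\begin{proof}
It remains to compare the arrows with a given source $f\colon x\to y$. Recall the description of $f$ in terms of its surgery datum. We have $L_f=\fib(V\to\Sigma DS_f)$ and $V_y=L_f/S_f$. The form $q_y$ is obtained by (Q2) from $q|_{L_f}$ and the null-homotopies of $q|_{S_f}$ and of the pairing between $S_f$ and $L_f$.

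An arrow out of $S_f$ in $\Surg(x)$ is a map $S_f\to S''$ over $V$, with a null-homotopy of $q|_{S''}$ that extends the given one. By (Q2), such a null-homotopy consists of two pieces of data.
\begin{itemize}
\item The first is a null-homotopy of the pairing between $S_f$ and $S''$, extending the given one. This is a factorization $S_f\to S''\to L_f$, or equivalently a map $S'=S''/S_f\to V_y$.
\item The second is a null-homotopy of the induced form on $S'$, which is $q_y|_{S'}$.
\end{itemize}
Together these form an object of $\Surg(y)$, that is, a morphism $g$ out of $y$. It satisfies $S_{gf}=L_f\times_{V_y}S'=S''$, as required.

It follows that $\Fac(f)\simeq\C_{/S_f}$, which gives (L1). Condition (L2) holds because $\theta$ is symmetric monoidal and $\He(\C,\Q)\to\C$ reflects pullbacks.
\end{proof}

\section{Linear categories}\label{sec:lin}

In this section we prove Theorem~\ref{thm:A}. We fix a linear category $\X$ and extract from it first a stable $\infty$-category, then a Poincar\'e structure, and finally a covering $\X\to\Cob(\C,\Q)$.

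\subsection{The stable category}

\begin{lemma}\label{lem:px}
For $x\in\X$, the $\infty$-category $\C_x=\Fac(\id_x)$ is stable and $\X_{x/}$ has pullbacks. Writing $o=\id_x$, the functor
\[
p_x\colon\X_{x/}\to\C_x,\qquad f\mapsto\Sigma(o\times_fo),
\]
is a right fibration. It is left inverse to the forgetful functor $s\colon\C_x\to\X_{x/}$.
\end{lemma}
\begin{proof}
The first two assertions are immediate from (L1), since $\C_x$ is pointed and the slices of $\X_{x/}$ have products. Clearly $p_xs\simeq\id$.

Fix $f$, and for $k\in\Fac(f)$ put $K(k)=k\times_fo\in\C_x$. Consider a diagram in $\Fac(f)$ of the form
\[
\begin{tikzcd}[sep=small]
K(o)\ar[r]\ar[d]&K\ar[r]\ar[d]&o\ar[d]\\ o\ar[r]&k\ar[r]&f
\end{tikzcd}
\]
whose outer rectangle is the defining pullback. By (L1) and pasting, the left square is a pushout if and only if the right square is a pullback. Hence $k\mapsto K(k)$ is an equivalence $\Fac(f)\simeq(\C_x)_{K(o)/}$. As the left square is then also a pullback, the fibre of $K(o)\to K(k)$ is $o\times_ko$. So $k\mapsto o\times_ko$ is an equivalence $\Fac(f)\simeq(\C_x)_{/K(o)}$, which says that $p_x$ is a right fibration.
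\end{proof}

Put $\C=\C_\one$ and $p=p_\one\colon\HH\to\C$. As a right fibration, $p$ is conservative, and it preserves and reflects pullbacks. By (L2) it is symmetric monoidal. It is therefore classified by a presheaf of commutative monoids $A$ with $A(0)\simeq*$. We call the points of $A(T)$ \emph{forms} on $T$. The zero form is $sT$, and a form $h$ is null if and only if there is a morphism $h\to\emp$.

\begin{lemma}
The functor $p$ is excisive.
\end{lemma}
\begin{proof}
Consider a square in $\X$ with initial vertex $c$. Each null-bordism $h$ of $c$ determines a lift of the square to $\HH$. Whether this lift is a pullback does not depend on $h$, because $\HH_{h/}\simeq\X_{c/}$ and $\HH_{h/}\to\HH$ creates pullbacks.

Now consider the tensor square of $(h,u,v)$. If $h=h_1\otimes h_2$ with $h_1\colon\one\to a$ and $h_2\colon\one\to b$, then $p$ sends it to a pullback, since $p$ is symmetric monoidal. So the tensor square is a pullback whenever $a$ and $b$ both have null-bordisms. In general, tensor the square with $\coev_a$. Its image under $p$ changes by adding a constant square. The new initial vertex can be regrouped as $(a\otimes a^\vee)\otimes(a\otimes b)$, with $u$ acting on the first factor and $v$ on the second. Both factors have null-bordisms, so the new square is a pullback, and hence so is the original one.
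\end{proof}

By Proposition~\ref{prop:under} there is a unique functor $\X\to\Span(\C)$ with $T=p\tau$. We use the notation of Section~\ref{sec:fields} for this functor; the two meanings of $A$ agree.

\begin{obs}\label{obs:retract}
Let $h=sT\colon\one\to x$, with its retraction $r\colon x\to\one$. Then $L_h\times_{V_x}L_r\simeq0$, so $V_x\simeq L_h\oplus L_r$ and $T\simeq\Omega L_r$. Thus every object of $\C$ is a retract of $\Omega V_x=p(\coev_x)$ for some $x$. For this $x$ the form $\coev_x$ is null, since $(h^\vee\otimes r)\coev_x\simeq rh\simeq\id$.
\end{obs}

\begin{lemma}\label{lem:S}
For every $x$, the functor $S\colon\X_{x/}\to\C_{/V_x}$ is a right fibration.
\end{lemma}
\begin{proof}
It suffices to prove this for the composite to $\C$. By \eqref{eq:cof}, $S_f$ is the cofibre of $p(\coev_x)\to p(f^t)$. Since $f\mapsto f^t$ is a right adjoint, $S$ preserves pullbacks, and $S_{\id}=0$. Hence $S\simeq S'p_x$, where $S'=S|_{\C_x}$ is exact. By Lemma~\ref{lem:px} it is enough to show that $S'$ is an equivalence.

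For $g\in\C_x$ we have $S'(g)\simeq p(g^t\times_{\coev_x}\emp)$. So $S'$ is right adjoint to $x\otimes-\colon\C\to\C_x$. The unit is an equivalence, as $p$ is symmetric monoidal. It remains to see that $S'$ is conservative.

Suppose that $g\colon x\to y$ has a retraction $r$ and that $S_g\simeq 0$. The morphism $\id_{y^\vee}\otimes g$ defines a map out of $r^t$ in $\HH$. By \eqref{eq:cof}, its image under $p$ has cofibre $S_{\id\otimes g}\simeq S_g\simeq0$. So $\id_{y^\vee}\otimes g$ is invertible, and therefore $g\circ-\colon\X(y,x)\to\X(y,y)$ is an equivalence. Thus $g$ has a section as well as a retraction.
\end{proof}

\begin{obs}\label{obs:M}
Let $e=(x,v)\in\E_U$. The comma category defining $M_U(e)$ consists of objects $f\in\X_{x/}$ with a map $U\to S_f$ over $V_x$. By Lemma~\ref{lem:S}, those for which this map is invertible form a coreflective subgroupoid. So $M_U(e)$ is the fibre of $\X_{x/}\to\C_{/V_x}$ over $v$.

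Now let $h\colon\one\to x$ be a form on $T$, and let $T\to T'\to U$ be a cofibre sequence. By \eqref{eq:cof}, the right fibration $\HH_{h/}\to\C_{T/}\simeq\C_{/\Sigma T}$ factors through $\C_{/V_x}$. We therefore have a map
\begin{equation}\label{eq:ext}
\{\text{forms on $T'$ extending $h$}\}\longrightarrow\{\text{lifts of $U\to\Sigma T$ to $V_x$}\},
\end{equation}
whose fibre over $v$ is $M_U(x,v)$.

Take $T'=T\oplus U$. The target of \eqref{eq:ext} is then $\Map(U,L_h)$, and an extension $h'$ is sent to the composite $U\to T_{h'}\to L_{h'}\to L_h$. A map $l\colon U\to L_h$ is the same as a morphism $\one\to e$ of $\E_U$ over $h$. The fibre over $l$ is $M_U(e)$, and the induced map $M_U(e)\to M_U(\one)=A(U)$ is restriction to $U$. For $l=0$ this is an equivalence by Lemma~\ref{lem:comma}(ii).

For $k\in A(U)$, let $R(h,k)$ be the fibre of $A(T\oplus U)\to A(T)\times A(U)$ over $(h,k)$. We conclude that the map
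\begin{equation}\label{eq:lambda}
\lambda_h\colon R(h,k)\longrightarrow\Map(U,L_h)
\end{equation}
has contractible fibre over $0$, consisting of $h\otimes k$.
\end{obs}

\subsection{The Poincar\'e structure}

Let $\Q$ be the quadratic functor with $\Omega^\infty\Q\simeq P_2A$ given by Lemma~\ref{lem:P2}. The map $A\to P_2A$ defines a symmetric monoidal functor $G\colon\HH\to\He(\C,\Q)$ over $\C$. By Theorem~\ref{thm:fields} there is a unique
\[
F\colon\X\longrightarrow\Iso(\C,\Q)\qquad\text{with}\qquad\theta F_{\one/}\simeq G .
\]

\begin{propn}\label{prop:poinc}
The pair $(\C,\Q)$ is Poincar\'e, and $F$ takes values in $\Cob(\C,\Q)$.
\end{propn}
\begin{proof}
For a form $h$ on $T$, the pairing $\nu_{Fh}$ defines a map of exact functors $\hom(-,L_h)\to B(-,T)$. Call $h$ \emph{good} if this is an equivalence. By shifting, this can be tested after applying $\Omega^{\infty+1}$. We first show that every form is good.

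By Observation~\ref{obs:pair}(i), the polarization map $R(h,k)\to\Omega^\infty B(U,T)$ is the composite of $\lambda_h$ with the map induced by $\nu_{Fh}$. Let $P(h,k)$ be the assertion that the polarization map is an equivalence on loop spaces at $h\otimes k$. By \eqref{eq:lambda}, $\lambda_h$ is such an equivalence. So $h$ is good if and only if, for each $U$, the assertion $P(h,k)$ holds for one, or equivalently for every, $k\in A(U)$. Note that $P(h,k)$ is symmetric in $h$ and $k$.

The second cross-effect of $\Omega A$ is
\[
\Omega R(sT,sU)\simeq\Omega\Map(U,L_{sT}).
\]
This is excisive in $U$, and so by symmetry also in $T$. The second cross-effect of $P_2\Omega A\simeq\Omega^{\infty+1}\Q$ is the multilinearization of that of $\Omega A$; see \cite[\S6]{Goo} or \cite[\S6.1.3]{HA}. Hence $P(sT,sU)$ holds, and null forms are good. Then $P(sT,k)$ holds for every $k$, and by symmetry every form is good.

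In particular $B(-,T)$ is representable, say by $DT$. By Observation~\ref{obs:pair}(ii), goodness of $\coev_x$ says that the form of $F(x)$ induces an equivalence $V_x\to\Sigma DV_x$. By symmetry of the form, this map is the composite of $V_x\to DDV_x$ with its own dual, so $V_x\to DDV_x$ is an equivalence. By Observation~\ref{obs:retract} the same holds for every object of $\C$, so $(\C,\Q)$ is Poincar\'e. Finally, $\nu_{Ff}$ is perfect for every $f$ because $f^t$ is good.
\end{proof}

\begin{lemma}\label{lem:group}
The presheaf $A$ takes values in groups, and the map
\[
A(T\oplus U)\longrightarrow A(T)\times A(U)\times\Omega^\infty B(U,T)
\]
is an equivalence.
\end{lemma}
\begin{proof}
By \eqref{eq:lambda} and Proposition~\ref{prop:poinc}, this map of commutative monoids has contractible fibres over the points $(h,k,0)$. In particular, a form on $T\oplus U$ whose pairing between the summands is null is the orthogonal sum of its restrictions.

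We claim that every $b\in\pi_0B(U,T)$ is the pairing of a form on $T\oplus U$ that is null on $T$. By Observation~\ref{obs:retract}, $T$ is a retract of $T_c$ for a null form $c=\coev_x$. Let $d=\ev\circ c\colon\one\to\one$ be the trace of $\id_x$. With $V=V_x$, the map $T_d=L_d\to L_c$ is a projection $V\times_{V\oplus V}V\to V$, where both maps to $V\oplus V$ are the diagonal. So it has a section. Since $c$ is good, Observation~\ref{obs:pair}(i) shows that every pairing between $U$ and $T_c$ is induced from $d$ by some map $U\to T_d$. Extend $b$ to $T_c$ using the retraction, choose such a map, and restrict $d$ along $T\oplus U\to T_d$. This proves the claim.

Choose accordingly a form $u$ on $DT\oplus T$ that is null on $DT$ and has the tautological pairing, and let $n=u|_T$. For $q\in A(T)$, let $b_q\in\pi_0B(T,T)$ be the pairing of $\nabla^*q$, where $\nabla\colon T\oplus T\to T$ is the fold map. This class is symmetric, and it is additive in $q$. For $\beta\colon T\to DT$, the form $u_\beta=(\beta,\id)^*u\in A(T)$ satisfies $b_{u_\beta}=\beta+\beta^\dagger+b_n$, where $\beta^\dagger$ is the transpose. Given $q$, put
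\[
\beta=-(b_q+b_n),\qquad w=q+q+n+u_\beta .
\]
Then $b_w=0$, so $\nabla^*w$ is the orthogonal sum of two copies of $w$. Restricting along $(1,-1)\colon T\to T\oplus T$ gives $w+(-1)^*w\simeq0$. Hence $q$ is invertible.

The map in the statement is now a map of groups with contractible fibre. It is surjective on $\pi_0$ by the claim.
\end{proof}

\subsection{Recognition}

\begin{lemma}\label{lem:Minv}
The functor $M_U$ inverts every morphism of $\E_U$.
\end{lemma}
\begin{proof}
By Observation~\ref{obs:M} and Lemma~\ref{lem:group}, $M_U$ inverts all morphisms out of $\one$. It therefore inverts $e\to e'$ whenever there is a morphism $\one\to e$. By Lemma~\ref{lem:comma}(i), it is enough that there is a morphism $\one\to e\otimes zw$ for some $w$.

Let $e\to e'$ be arbitrary. If $M_U(e)$ is empty, then so is $M_U(e')$. Otherwise there is a morphism $e\to zy$, and hence a morphism $\one\to e^\vee\otimes zy$. Then
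\[
M_U(e^\vee)\simeq M_U(e^\vee\otimes zy)\simeq M_U(\one)
\]
is non-empty. So there is a morphism $e^\vee\to zw$, whose transpose is a morphism $\one\to e\otimes zw$.
\end{proof}

\begin{thm}\label{thm:recog}
The map $A\to\Omega^\infty\Q$ is an equivalence, and $F\colon\X\to\Cob(\C,\Q)$ is a covering.
\end{thm}
\begin{proof}
Put $\Y=\Cob(\C,\Q)$ and $A'=\Omega^\infty\Q$. By Proposition~\ref{prop:surg}, $\Y$ is linear, with stable category $\C$ and presheaf of forms $A'$. Its associated functor to $\Span(\C)$ is the forgetful one. So all of the above applies to $\Y$ as well, and $F$ induces maps $M^\X_U(e)\to M^\Y_U(Fe)$ compatible with Observation~\ref{obs:M}.

Fix $U$, and apply \eqref{eq:ext} to $h=s\Omega U\colon\one\to x$ and the cofibre sequence $\Omega U\to0\to U$. The source is the space $\Omega A(\Omega U)$ of retractions of $h$. Call the target $\Lambda$. The canonical retraction $r$ has $L_r=S_r\simeq U$ and maps to a point $v\in\Lambda$. It defines a morphism $\rho\colon(x,v)\to\one$ in $\E_U$. By Lemma~\ref{lem:Minv}, $\rho$ identifies $A(U)=M_U(\one)$ with $M_U(x,v)$. So we have a fibre sequence
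\[
A(U)\xrightarrow{\ \sigma\ }\Omega A(\Omega U)\longrightarrow\Lambda
\]
over the point $v$.

The map $\sigma$ sends $k$ to the restriction of $kr\in\X_{x/}$ along the diagonal $U\to S_{kr}\simeq U\oplus U$. Viewed in $\HH_{h/}$, this is the restriction of $k$ along $0\to U$, with the trivialization over $\Omega U$ coming from the cofibre sequence $\Omega U\to0\to U$. So, up to the orientation of loops, $\sigma$ is the canonical map. The same description holds for $\Y$, with the same space $\Lambda$ and compatibly with $F$. Hence the square
\begin{equation}\label{eq:square}
\begin{tikzcd}[sep=small]
A(U)\ar[r]\ar[d]&\Omega A(\Omega U)\ar[d]\\ A'(U)\ar[r]&\Omega A'(\Omega U)
\end{tikzcd}
\end{equation}
is a pullback.

Let $K$ be the fibre of $A\to A'$. By \eqref{eq:square}, the canonical map $K(U)\to\Omega K(\Omega U)$ is an equivalence, so $K$ is excisive \cite[Proposition 1.4.2.13]{HA}. As $P_2$ is left exact,
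\[
K\simeq P_2K\simeq\fib(P_2A\to P_2A')\simeq* .
\]
Thus the right vertical map in \eqref{eq:square} is an equivalence, and hence so is the left one. This proves the first assertion, and shows that $F_{\one/}$ is an equivalence.

For any $x$, the functor $\X_{x/}\to\Y_{Fx/}$ is a map of right fibrations over $\C_{/V_x}$. On fibres it is $M^\X_U(e)\to M_U^\Y(Fe)$. To see that this is an equivalence we may replace $e$ by $e\otimes z(x^\vee)$, by Lemma~\ref{lem:comma}(i). So we may assume that $x$ has a null-bordism, and then the assertion follows because $F_{\one/}$ is an equivalence. Hence $F$ is a left fibration.
\end{proof}

\subsection{Functors}

It remains to identify the functors out of a linear category.

\begin{lemma}\label{lem:exact}
Let $\C'$ be stable. Composition with $p$ is an equivalence from exact functors $\C\to\C'$ to excisive functors $\HH\to\C'$.
\end{lemma}
\begin{proof}
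Clearly $\varphi p$ is excisive if $\varphi$ is exact. Since $ps\simeq\id$, it suffices to show for excisive $N$ that $Ns$ is exact and that $N\simeq Nsp$, naturally in $N$.

For a form $h$ on $T$, write $h_0=sT$. The morphism $h\otimes h_0\to h\otimes\emp=h$ lies over the first projection $T\oplus T\to T$. As $p$ is a right fibration, the diagonal lifts to a section $a_h\colon h\to h\otimes h_0$, natural in $h$. The first component of $N(a_h)$ is the identity. Its second component is a natural map $\eta_h\colon N(h)\to N(h_0)$. This is an equivalence for $h=h_0$, since it is then induced by a morphism over $\id_T$.

Let $h^-$ be an inverse of $h$ in $A(T)$. The diagonal lifts to a morphism $b\colon h_0\to h\otimes h^-$. Let $\zeta\colon N(h_0)\to N(h)$ be the first component of $N(b)$. Two morphisms of $\HH$ with the same target and the same image in $\C$ differ by an equivalence of their sources. We apply this twice to lifts of the diagonal $T\to T^{\oplus3}$.
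\begin{itemize}
\item Compare $(a_h\otimes\id)b$ with $(b\otimes\id)a_{h_0}$, after reordering the factors. Their components in $N(h_0)$ are $\eta_h\zeta$ and $\eta_{h_0}$. So $\eta_h\zeta$ is an equivalence.
\item Compare $(\id\otimes b)a_h\colon h\to h\otimes h\otimes h^-$ with its composite with the exchange of the first two factors. Their first components are $\id$ and $\zeta\eta_h$. So $\zeta\eta_h$ is an equivalence.
\end{itemize}
Hence $\eta\colon N\to Nsp$ is an equivalence.

The functor $Ns$ preserves direct sums, and it preserves the pushout squares obtained by applying $p$ to tensor squares. Consider the transposed gluing square of $\coev_x$ and $\ev$. Its image under $p$ is the pushout of two copies of a split epimorphism $\Omega(V_x\oplus V_x)\to\Omega V_x$ with fibre $\Omega V_x$. This is the sum of a constant square and the suspension square of $\Omega V_x$. By Observation~\ref{obs:retract}, $Ns$ preserves all suspension squares, so it is exact.
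\end{proof}

\begin{propn}\label{prop:functors}
For every Poincar\'e $\infty$-category $(\C',\Q')$, composition with $F$ gives an equivalence
\[
\Map_{\Catp}\bigl((\C,\Q),(\C',\Q')\bigr)\longrightarrow\Map^\otimes\bigl(\X,\Cob(\C',\Q')\bigr).
\]
\end{propn}
\begin{proof}
By Theorem~\ref{thm:fields}, Lemma~\ref{lem:exact} and Observation~\ref{obs:lifts}, a symmetric monoidal functor $\X\to\Iso(\C',\Q')$ is the same as an exact functor $\varphi\colon\C\to\C'$ with a map of commutative monoids $A\to\Omega^\infty\Q'\varphi^\op$. By Theorem~\ref{thm:recog} and Lemma~\ref{lem:P2}, this is a hermitian functor $(\C,\Q)\to(\C',\Q')$. By naturality of $\theta$, the corresponding functor out of $\X$ is $\Iso(\varphi)F$.

If $\varphi$ preserves the duality, this functor lands in $\Cob(\C',\Q')$. Conversely, the pairing $\nu$ of the image of $sT$ is adjoint to the comparison map $\varphi DT\to D'\varphi T$. So if the functor lands in $\Cob(\C',\Q')$, then $\varphi$ preserves the duality.
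\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By \cite[\S4]{CDH2}, $\|\Cob(\C,\Q)\|$ is the connective cover of $\Sigma\GW(\C,\Q)$. The functor in the statement takes linear values by Proposition~\ref{prop:surg} and Observation~\ref{obs:cover}. It is essentially surjective by Theorem~\ref{thm:recog}.

Let $\X=\Y\times_{\|\Y\|}E$ with $\Y=\Cob(\C,\Q)$. Then $\X_{\one/}\simeq\He(\C,\Q)$. So the Poincar\'e $\infty$-category of $\X$ is $(\C,\Q)$, and $F$ is the projection by Theorem~\ref{thm:fields}. For a second such category $\X'$ we have
\[
\Map^\otimes(\X,\X')\simeq\Map^\otimes(\X,\Y')\times_{\Map(E,\|\Y'\|)}\Map(E,E'),
\]
and Proposition~\ref{prop:functors} identifies this with the space of maps between the given data.
\end{proof}

In particular, $\X\mapsto(\C,\Q)$ is left adjoint to $\Cob$, viewed as a functor to linear categories, and the unit is a covering. We call this left adjoint the \emph{reflection}.

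\section{Linear categorical spectra}\label{sec:spectra}

We now pass to categorical spectra by unfolding them, and prove Theorem~\ref{thm:B}.

\subsection{The metabolic complex}

A \emph{categorical chain complex} consists of fibre sequences of rigid categories $Z_k\to W_k\to Z_{k-1}$ for $k\in\mathbb Z$, where each $W_k\to Z_{k-1}$ is a symmetric monoidal cocartesian fibration. Morphisms of complexes preserve cocartesian morphisms. A complex is \emph{complete} if cocartesian transport of the unit, $(Z_{k-1})_{\one/}\to W_k$, is an equivalence on cores for all $k$. We use the following results of \cite[\S\S4.2, 4.4, 4.5, 5.2]{HN}.
\begin{enumerate}
\item[(U1)] Left rigid categorical spectra are equivalent to complete complexes. An ordinary spectrum $E$ corresponds to $Z_k=\Omega^{\infty+k}E$ and $W_k=0$.
\item[(U2)] The inclusion of spectra has a left adjoint $\LS$, and $\pi_0\|Z_k\|\cong\pi_k\LS$ for a complete complex. The sequences $\|Z_k\|\to\|W_k\|\to\|Z_{k-1}\|$ are fibre sequences.
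\item[(U3)] The categories $Z_k=\Cob(\C,\Q^{[-k-1]})$ and $W_k=\Cob(\Met(\C,\Q^{[-k]}))$ form a complex, functorially in $(\C,\Q)$. Its completion is $\Cob_{-\infty,\infty}(\C,\Q)$, and $\LS$ of this is $\mathrm L(\C,\Q)$.
\end{enumerate}
Here $\Met(\C,\Q)$ is $\Ar(\C)$ with $\Q^{\mathrm{met}}(L\to V)=\fib(\Q(V)\to\Q(L))$. Write $\mathrm{src}$ and $\mathrm{tgt}$ for the source and target functors. The functor $\mathrm{tgt}$ has the left adjoint $g(V)=(0\to V)$ and the right adjoint $i(V)=(V=V)$, and $i$ is also left adjoint to $\mathrm{src}$. The duality exchanges the images of $g$ and $i$.

From \cite[\S1.2]{CDH2} we use the following. A Poincar\'e functor $(\W,\Phi)\to(\Z,\Psi)$ is a split Poincar\'e--Verdier projection if it has a fully faithful left adjoint $g$ such that $\Phi g^\op\to\Psi$ is an equivalence. Every such projection, with kernel $\K$, is the pullback of $\Met(\K^{[1]})\to\K^{[1]}$ along a Poincar\'e functor $\Z\to\K^{[1]}$.

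\begin{lemma}\label{lem:split}
Let $\partial\colon W\to Z$ be a symmetric monoidal functor of linear categories that is a cocartesian fibration. Its reflection $\pi\colon\W\to\Z$ is a split Poincar\'e--Verdier projection. A null-bordism $k$ in $W$ is $\partial$-cocartesian if and only if $p(k)$ lies in the image of the left adjoint $g$ of $\pi$.
\end{lemma}
\begin{proof}
Cocartesian lifts give a fully faithful left adjoint $\ell$ of $W_{\one/}\to Z_{\one/}$. On slices over $\emp$ it induces a fully faithful left adjoint $g$ of $\pi$.

Let $U=p(\ell h)$, and let $k_0\to\ell h$ be the lift of the counit $g\pi U\to U$. It lies over an equivalence in $Z_{\one/}$, so it has a section. Thus $U$ is a retract of $g\pi U$, and so lies in the image of $g$. Conversely, suppose that $p(k)$ lies in the image of $g$. The counit $\ell\partial k\to k$ then lies over a map between objects in the image of $g$ that is inverted by $\pi$. So it is an equivalence.

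Therefore $\ell$ identifies $\He(\Z)$ with the part of $\He(\W)$ over the image of $g$. This says that $\Phi g^\op\to\Psi$ is an equivalence on $\Omega^\infty$, hence an equivalence.
\end{proof}

\begin{lemma}\label{lem:complete}
The complex in \textup{(U3)} is already complete.
\end{lemma}
\begin{proof}
Fix an object $x=(L\to V)$ of $W_k$. By Lemma~\ref{lem:split} and duality, the cocartesian null-bordisms of $x$ are the Lagrangians $w\to x$ with $w$ in the image of $i$. Since $w\to x\to Dw$ is exact and $\mathrm{src}(Dw)=0$, the map $w\to x$ must be the counit $i(L)\to x$. As $\Q^{\mathrm{met}}(iL)=0$, the counit has a contractible space of isotropic structures. It is a Lagrangian because $L\to V$ is one. So every object of $W_k$ has a contractible space of cocartesian null-bordisms.
\end{proof}

\subsection{Coverings}

Call a map of complete complexes a \emph{covering} if it is a covering on every term.

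\begin{lemma}\label{lem:spcover}
For a left rigid categorical spectrum $\sY$, the functor $E\mapsto\sY\times_{\LS\sY}E$ is an equivalence from spectra over $\LS\sY$ to coverings of $\sY$. Its inverse is $\LS$.
\end{lemma}
\begin{proof}
Pullbacks of complete complexes are computed termwise, so the functor produces coverings. Let $\sX\to\sY$ be any covering. Its fibre $P$ is a complete complex of groupoids, that is, a spectrum. By completeness, the coverings $W_k\sX\to W_k\sY$ are equivalences on cores, and hence equivalences. The spaces $\|W_k\|$ are connected. So by (U2), for both $\sX$ and $\sY$ the sequence
\[
\pi_1\|W_{k+1}\|\to\pi_1\|Z_k\|\to\pi_{k+1}\LS\to0
\]
is exact. The covering $Z_k\sX\to Z_k\sY$ gives an exact sequence
\[
\pi_1\|Z_k\sX\|\to\pi_1\|Z_k\sY\|\to\pi_kP\to\pi_k\LS\sX\to\pi_k\LS\sY .
\]
Dividing the first two terms by the images of $\pi_1\|W_{k+1}\|$ preserves exactness, and turns them into $\pi_{k+1}\LS\sX$ and $\pi_{k+1}\LS\sY$. By the five lemma, $P\to\LS\sX\to\LS\sY$ is a fibre sequence.

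It follows that $\LS(\sY\times_{\LS\sY}E)\simeq E$. It also follows that $\sX\to\sY\times_{\LS\sY}\LS\sX$ is, on each $Z_k$, a covering with trivial fibre over the unit that is bijective on $\pi_0\|Z_k\|$. So it is an equivalence.
\end{proof}

\begin{propn}\label{prop:spff}
Let $\sX\to\Cob_{-\infty,\infty}(\C,\Q)$ be a covering. Then maps $\sX\to\Cob_{-\infty,\infty}(\C',\Q')$ are equivalent to Poincar\'e functors $(\C,\Q)\to(\C',\Q')$.
\end{propn}
\begin{proof}
The space of maps is the limit of a zigzag. Its terms are the spaces of maps between the categories $Z_k$, and the spaces of maps between the fibrations $W_k\to Z_{k-1}$. The space of Poincar\'e functors maps to this zigzag, and it suffices to show that it does so by equivalences. For the terms $Z_k$ this is Proposition~\ref{prop:functors}.

For the other terms we suppress the shifts. By Proposition~\ref{prop:functors} and Lemma~\ref{lem:split}, the maps of fibrations form a union of components in the space of pairs $(\varphi,\psi)$. Here $\varphi\colon(\C,\Q)\to(\C',\Q')$ is Poincar\'e, and $\psi\colon\Met(\C,\Q)\to\Met(\C',\Q')$ is a Poincar\'e functor over $\varphi$ that preserves the image of $g$. It suffices to show that $\Met(\varphi)$ is the unique such $\psi$.

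The underlying functor of $\psi$ is an exact functor $\mathrm{src}\circ\psi$ with a transformation to $\varphi\circ\mathrm{tgt}$. The former vanishes on the image of $g$, so it is uniquely of the form $\varphi'\circ\mathrm{src}$. By the adjunction $i\dashv\mathrm{src}$, the transformation is the same as a map $\varphi'\to\varphi$. This map is an equivalence, since by duality $\psi$ also preserves the image of $i$. So the underlying functor is uniquely $\Ar(\varphi)$.

A compatible hermitian structure on it is a null-homotopy of a map $\Q^{\mathrm{met}}\to\mathrm{src}^*\varphi^*\Q'$. By the same adjunction, the spectrum of such maps is $\hom(i^*\Q^{\mathrm{met}},\varphi^*\Q')$. This vanishes, since $i^*\Q^{\mathrm{met}}=0$.
\end{proof}

\subsection{Recognition of categorical spectra}

\begin{propn}\label{prop:sprecog}
Every idempotent complete linear categorical spectrum $\sX$ is a covering of $\Cob_{-\infty,\infty}(\C,\Q)$, for an idempotent complete Poincar\'e $\infty$-category $(\C,\Q)$.
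\end{propn}
\begin{proof}
Fix $k$, and let $\K\to\W\to\Z$ be the reflection of $Z_k\to W_k\to Z_{k-1}$. Since undercategories preserve fibres, $\K$ is the kernel of $\W\to\Z$. By Lemma~\ref{lem:split}, this sequence is pulled back from the metabolic sequence along a Poincar\'e functor $\varphi\colon\Z\to\K^{[1]}$. We show that $\varphi$ is an equivalence.

By completeness $W_k^\simeq\simeq\He(\Z)^\simeq$, and the unit component of this monoid is contractible and is its only invertible component. So the covering $W_k\to\Cob(\W)$ has trivial fibre over the unit. It is therefore fully faithful, with image closed under bordism. Now
\[
\Cob(\W)\simeq\Cob(\Z)\times_{\Cob(\K^{[1]})}\Cob(\Met(\K^{[1]})).
\]
By Lemma~\ref{lem:split}, the functors $W_k\to\Cob(\W)\to\Cob(\Met(\K^{[1]}))$ preserve cocartesian null-bordisms. So by Lemma~\ref{lem:complete}, the inclusion $W_k^\simeq\to\Cob(\W)^\simeq$ is given on the fibre over $y\in\Cob(\Z)$ by
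\begin{equation}\label{eq:phi}
\Cob(\varphi)\colon\Map(0,y)\longrightarrow\Map(0,\varphi y).
\end{equation}
These maps are thus inclusions of path components.

By rigidity, $\Cob(\varphi)$ is a monomorphism on all mapping spaces. Passing to slices, so are $\He(\varphi)$ and $\varphi$. An exact functor with this property is fully faithful, by shifting. Since $\Map_{\He}(sT,\emp)$ is $\Omega^{\infty+1}$ of the quadratic functor at $T$, the map of quadratic functors is an equivalence on $\Omega^{\infty+2}$, and hence an equivalence.

For $T\in\K$, the target of $sT$ is an object of $\Cob(\K)\subseteq\Cob(\W)$ with a null-bordism. So it lies in $W_k$, and thus in the image of \eqref{eq:phi} for $y=0$. Its underlying object has a shift of $T$ as a retract. As $\Z$ is idempotent complete, $T$ lies in the image of $\varphi$. So $\varphi$ is an equivalence.

Let $(\C,\Q)$ be the reflection of $Z_{-1}$. Using the equivalences $\varphi$ inductively in both directions, we identify the reflection of the whole complex with the complex of metabolic sequences of the shifts of $(\C,\Q)$. The units of the reflection are coverings. They induce equivalences on undercategories, so they preserve cocartesian morphisms. They therefore define the required covering.
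\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\sY'=\Cob_{-\infty,\infty}(\C',\Q')$. For any $\sX$, (U2) and (U3) give
\[
\Map(\sX,\sY'\times_{\mathrm L(\C',\Q')}E')\simeq\Map(\sX,\sY')\times_{\Map(\LS\sX,\mathrm L(\C',\Q'))}\Map(\LS\sX,E').
\]
So full faithfulness follows from Lemma~\ref{lem:spcover} and Proposition~\ref{prop:spff}. The values of the functor are linear, by Lemma~\ref{lem:complete} and Theorem~\ref{thm:A}, and their categories of cycles have stable category $\C$. The description of the image is then Proposition~\ref{prop:sprecog}, together with Lemma~\ref{lem:spcover}. Finally, the space of invertible objects of an algebraic bordism category is contractible. So the invertible objects in $Z_k$ of the pullback form the space $\Omega^{\infty+k}\fib(E\to\mathrm L(\C,\Q))$.
\end{proof}

\section{Examples and applications}\label{sec:ex}

\subsection{The two axioms}

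\begin{ex}
Let $\X$ be a non-zero rigid category that is stable. Then $\Fac(f)$ is the slice of $\X$ over the cofibre of $f$, so (L1) holds. Condition (L2) fails for $h=k=(\one\to0)$.
\end{ex}

\begin{ex}
Let $\X$ be the category of closed $(d-1)$-manifolds and $d$-dimensional bordisms, with $d\geq1$. Null-bordisms are compact $d$-manifolds, and a morphism between them attaches a bordism to the boundary. Condition (L2) holds, since only the empty manifold can lie in both parts of a disjoint union. Condition (L1) fails, since $\Fac(\id_\one)$ is trivial while $\X_{\one/}$ is not.

Theorem~\ref{thm:C} still applies. It identifies field theories $\X\to\Iso(\C,\Q)$ with homology theories on compact $d$-manifolds that satisfy Mayer--Vietoris for tensor squares and carry a natural intersection form, additive in disjoint unions. No extension to corners is assumed.
\end{ex}

\subsection{Locality and central extensions}

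Combining Theorems~\ref{thm:A} and~\ref{thm:B} shows that a single layer determines all the others.

\begin{cor}
For each $k\in\mathbb Z$, every symmetric monoidal functor $\Cob(\C,\Q^{[-k-1]})\to\Cob(\C',\Q'^{[-k-1]})$ extends uniquely to a map of categorical spectra
\[
\Cob_{-\infty,\infty}(\C,\Q)\longrightarrow\Cob_{-\infty,\infty}(\C',\Q').
\]
\end{cor}

Theorem~\ref{thm:B} also identifies what the cohomology of $L$-theory classifies.

\begin{cor}
Let $(\C,\Q)$ be an idempotent complete Poincar\'e $\infty$-category and $P$ a spectrum. The space of idempotent complete linear categorical spectra, equipped with identifications of their Poincar\'e $\infty$-category with $(\C,\Q)$ and of their Picard spectrum with $P$, is
\[
\Map_{\mathrm{Sp}}(\mathrm L(\C,\Q),\Sigma P).
\]
\end{cor}
\begin{proof}
By Theorem~\ref{thm:B}, this is the space of fibre sequences $P\to E\to\mathrm L(\C,\Q)$.
\end{proof}

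\end{document}
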